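\documentclass[oneside,12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\m}{\mathfrak m}
\newcommand{\tx}{\tilde x}
\newcommand{\tV}{\widetilde V}

\begin{document}

\title{N\'eron models of hyperbolic varieties}
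\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_K$ be a smooth projective variety over a number field $K$. We prove that if all geometric subvarieties of $X_K$ are of general type, then $X_K$ has a N\'eron model away from finitely many primes, although its reductions may contain rational curves at infinitely many primes. A smooth projective surface has such a model over every finite extension of $K$ if and only if it contains no rational curve. The proof uses jets with values in $B_{\mathrm{dR}}^+$.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a Dedekind scheme with function field $K$. A \emph{N\'eron model} of a smooth $K$-variety $X_K$ is a smooth separated model $X$ of finite type such that, for every smooth $S$-scheme $Y$, every morphism $Y_K\to X_K$ extends to $Y\to X$. Such models exist for abelian varieties (\cite{Ner}, \cite{BLR}) and, by a theorem of Liu and Tong (\cite{LT}, 4.1), for proper curves of positive genus. For other varieties one cannot expect them at every prime, because a flop is already an obstruction (Remark~\ref{flop}). The natural question is whether they exist at almost all primes.

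A smooth proper model is a N\'eron model if its geometric fibers contain no rational curve (\cite{LT}, 4.13; see also \cite{Qu}). Over a number field this condition does not spread out from the generic fiber. For instance, a compact quaternionic Shimura surface of neat level contains no rational curve, while its reductions at inert primes do. For Shimura varieties and period images, extension properties have been obtained from the abelian schemes or crystalline local systems that they carry (\cite{Vas}, \cite{VZ}, \cite{BST}, \cite{MY}). Our main result is that hyperbolicity alone is enough.

\begin{theorem}[Theorem~\ref{main}]
Let $X_K$ be a smooth projective variety over a number field $K$. Suppose that $X_{\overline K}$ contains no rational curve, and that its irreducible closed subvarieties of dimension at least $2$ are of general type. Then $X_K$ has a projective N\'eron model over a dense open subscheme of $\Spec\cO_K$.
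\end{theorem}

In dimension two this leads to a necessary and sufficient condition.

\begin{theorem}[Theorem~\ref{surfaces}]
Let $X_K$ be a smooth projective surface over a number field $K$. Then $X_{\overline K}$ contains no rational curve if and only if, for every finite extension $K'/K$, the surface $X_{K'}$ has a N\'eron model over a dense open subscheme of $\Spec\cO_{K'}$.
\end{theorem}

Both statements come from a bound which is uniform in the residue characteristic.

\begin{theorem}\label{discs}
Let $X_K\subseteq\mathbb P^{r_0}_K$ be a closed subvariety over a number field, whose geometric irreducible subvarieties of dimension at least $2$ are of general type. There is an integer $d_0$ with the following property. Let $k$ be an algebraically closed field of any characteristic $p>0$, and fix an embedding $K\to W(k)[1/p]$. Suppose that some $f\in W(k)[[z]]^{r_0+1}$ satisfies the equations of $X_K$ and generates a $(p,z)$-primary ideal. Then the special fiber of the closure of $X_K$ in $\mathbb P^{r_0}_{W(k)}$ contains a rational curve of degree at most $d_0$.
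\end{theorem}

The proof follows the pattern of a transcendence argument. We construct an approximate section of a negative line bundle on a space of jets. The maximum principle on the disc $|z|<1$ shows that it is small near the jets of $f$, and a zero estimate shows that it cannot be. The dimension count behind the construction is Demailly's (\cite{Dem}; see \cite{Cad} for algebraic versions). Jets with values in Witt vectors go back to Buium \cite{Bui}, and have recently been applied to Lang's conjectures (see \cite{EC}, \S2.1, and the work quoted there). They are attached to unramified points, whereas the exceptional curves which resolve $f$ can have any multiplicity in the special fiber, as for $f=(z^{p^j},p)$. We therefore use jets with values in a truncation of $B_{\mathrm{dR}}^+$. These do not form a variety. We handle them with the approximation lemma of Kedlaya and Scholze (\cite{Ked}, \cite{Sch}), and the zero estimate comes from a computation of Tate \cite{Tate}.

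The facts on period rings are collected in \S\ref{period}. The zero estimate is proved in \S\ref{zero} and the auxiliary section is constructed in \S\ref{aux}. In \S\ref{disc} we study the jets of a disc by means of infinitely near points. Theorem~\ref{discs} is proved in \S\ref{proof}, and N\'eron models are treated in \S\ref{neron}.

\medskip\noindent{\bf Notation:} We write $W=W(k)$ with $k$ algebraically closed, $L=W[1/p]$, and $C$ for a completed algebraic closure of $L$. We put $v=-\log|\cdot|$, with no normalization imposed on $v(p)$. Analytic spaces are those of Berkovich \cite{Ber}. Their points are viewed as points with values in a complete algebraically closed extension of $C$, to which our constructions also apply. Vectors carry the maximum norm, and $q$ always denotes a power of $p$.

\section{Truncated period rings}\label{period}

Fix $n\ge1$. A \emph{digit} is an element $a\in C$ with a compatible system of $p$-power roots, that is, an element of the tilt $C^\flat$. Choose such roots of $p$ and put
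\[
\xi=p-[p],\qquad A=W(\cO_{C^\flat})/(\xi^{n+1}),\qquad B=A[1/p]=B^+_{\mathrm{dR}}/(\xi^{n+1}).
\]
Fontaine's map $\theta\colon B\to C$ is $L$-linear, has kernel $\xi B$ and sends $[a]$ to $a$. Moreover $\xi^iA/\xi^{i+1}A\cong\cO_C$ for $i\le n$. So every $x\in B$ has \emph{expansions} $x=\sum_{i=0}^n[a_i]\xi^i$. They are not unique, since the choice of the roots of $a_i$ affects the later digits.

For $0<r_0\le\dots\le r_n$, let $B(r_0,\dots,r_n)$ be the $A$-module generated by the $[a]\xi^i$ with $|a|\le r_i$. By induction on $i$, every expansion of one of its elements satisfies $|a_i|\le r_i$. Hence $\|x\|=\max|a_i|$ is a well defined complete submultiplicative norm. For $D\ge1$, the module $A_D=B(1,D,\dots,D^n)$ is a local ring, and
\begin{equation}\label{unit}
x\in[\theta x]\,A_{D/|\theta x|}^\times\qquad\text{if }x\in A_D\text{ and }\theta x\ne0 .
\end{equation}
In particular $\|x\|\le|x|\,|p|^{-n}$ for $x\in L$.

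The next lemma is a form of \cite{Ked}, \S1.4 and \cite{Sch}, 6.5.

\begin{lemma}\label{approx}
Let $y\in B[T_1,\dots,T_l]$ and $\eta,M>0$. There exist $q$ and $G_0,\dots,G_n\in C[T^{1/q}]$ such that, for every tuple of digits $a$ bounded by $M$, one can write $y([a])=\sum y_i\xi^i$ with
\[
\|y_i\|\le\max(|G_i(a)|,\eta),\qquad|\theta y_i-G_i(a)|\le\max(|pG_i(a)|,\eta).
\]
Thus, if $r_0\ge\eta$, we have $y([a])\in B(r_0,\dots,r_n)$ if and only if $|G_i(a)|\le r_i$ for all $i$. If $y$ is multihomogeneous, the $G_i$ can be taken multihomogeneous of the same degree.
\end{lemma}

\begin{proof}
After rescaling, $M=1$ and $y([T])$ lifts to an element of $W(\cO_{C^\flat}[T^{1/p^\infty}])$. Consider the operation $[w]+pw'\mapsto[w]+[p]w'$, which preserves classes modulo $\xi$. Evaluate at $a$, and measure Witt vectors by the supremum of their Teichm\"uller coefficients. If $[p]w'$ is strictly smaller than $[w]$, the result is a Teichm\"uller element times a unit, and it stays so under further operations. Otherwise the size is multiplied by at most $|p|$.

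Let $y_0$ be the result of $j$ operations and let $G^\flat$ be its reduction modulo $p$. At each $a$, either $y_0\in[G^\flat](1+pA)$, or both $y_0$ and $[G^\flat]$ are divisible by $[p]^j$. Take $j$ large and let $G_0$ be a truncation of $\theta[G^\flat]\in\cO_C\langle T^{1/p^\infty}\rangle$. Now repeat with $(y-y_0)/\xi$. All these steps preserve homogeneity. The equivalence follows by induction on $i$.
\end{proof}

\begin{lemma}\label{cover}
Let $U$ be a smooth equidimensional affinoid space over $C$ and $b_1,\dots,b_l\in\cO(U)$. Let $\Phi=P/Q$ with $P\in B[T]^r$ and $Q\in B[T]$, where $(\theta Q)(b)$ is invertible on $U$. Let $\eta>0$. For $q$ large there are a closed polydisc $\mathbb D$ and a finite flat morphism $U'\to U\times\mathbb D$, with functions $b^{1/q}$ and $a_{j,i}^{1/q}$ on $U'$, such that:
\begin{enumerate}[{\rm(1)}]
\item any point of $U$, with any choice of roots of $b$ and any expansion of $\Phi([b])$, comes from a point of $U'$;
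\item at any point of $U'$, and for any choice of further roots, we have $\|\sum[a_i]\xi^i-\Phi([b])\|\le\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{unit}, $\Phi([b])$ and $Q([b])^{-1}$ are bounded by some $M_0\ge\eta$. Apply Lemma~\ref{approx} to the polynomials $Q\sum_iT_{j,i}\xi^i-P_j$, with precision $\eta/M_0$ and with $M>M_0$ bounding $b$. This gives $r(n+1)$ functions $G_{j,i}$. In the product of $U[b^{1/q}]$ with the polydisc $|a^{1/q}|\le M^{1/q}$, define $U'$ by $|G_{j,i}|\le\eta/M_0$. Then (1) and (2) hold. By (2) we have $|a|\le M_0<M$ on $U'$. So the morphism of affinoids $U'\to U\times\mathbb D$ given by the $G_{j,i}$ has no boundary, and is finite (\cite{Ber}, 2.5.13). It is flat because $U'$ is Cohen--Macaulay of the same pure dimension as the smooth target.
\end{proof}

Fix a compatible system $\zeta=(\zeta_q)$ of primitive roots of unity. The last lemma is a quantitative form of a computation of Tate (\cite{Tate}, \S3).

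\begin{lemma}\label{tate}
Let $E/C$ be a complete extension, and let $F_0$ be the completion of $E(a)$ for a Gauss norm with $|a|\in|C^\times|$. Put $G=\Gal(\overline F_0/F_0)$ and define $\chi\colon G\to\mathbb Z_p$ by $g(a^{1/q})=\zeta_q^{\chi(g)}a^{1/q}$. If $\alpha,\beta\in\overline F_0$ and $c\in F_0^\times$ are integral, then
\[
\int_Gv\bigl(g\alpha+\chi(g)c-\beta\bigr)\,dg\le v(c)+4v(p).
\]
\end{lemma}

\begin{proof}
The formula $g*\alpha=g\alpha+\chi(g)c$ defines an isometric action. Suppose the orbit of the closed ball of radius $r$ about $\alpha$ consists of $e$ balls, and let $h$ be the sum of a system of centers. Then $|gh-h+e\chi(g)c|\le r$ for all $g$. By Ax's theorem \cite{Ax}, applied to $\ker\chi$, the element $h$ is within $r|p|^{-2}$ of some $h'\in F_0(a^{1/q})$. In the orthogonal basis $(a^{j/q})_{0\le j<q}$, the constant coefficient of $gh'-h'$ vanishes. Taking $\chi(g)=1$, we get $|ec|\le r|p|^{-2}$.

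So the integrand is at least $v(c)+(2+x)v(p)$ only on a set of measure at most $p^{-x}$. Integrate over $x\ge0$.
\end{proof}

\section{A zero estimate}\label{zero}

\subsection{Sequences of fields}\label{sequences}
From here to the end of \S\ref{proof}, the data $W,L,C$ depend on an index $\nu\in\mathbb N$, which we omit. The prime $p$ may vary. We assume that $v(p)$ is rational and tends to $0$. Limits, the symbol $o(1)$ and all assertions are understood along a fixed nonprincipal ultrafilter. A \emph{constant} is independent of $\nu$, and radii are chosen with rational logarithms.

A sequence in $C$ or $B$ is \emph{moderate} if its norm is at most $e^{o(1)}$. It is \emph{small} if its norm is at most a constant less than $1$. The moderate sequences in $L$ form a henselian valuation ring, whose maximal ideal consists of the small ones. Its residue field $\kappa$ has characteristic $0$. In the same way $C$ gives an algebraically closed field $\kappa'\supseteq\kappa$. The image of a moderate sequence in $\kappa'$ is its \emph{shadow}. By Ax's theorem, $\kappa$ is the subfield of $\kappa'$ fixed by the product of the groups $\Gal(\overline L/L)$.

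By Hensel's lemma the two residue maps have compatible sections, which we fix. A variety over $\kappa$ then gives a sequence of varieties over $L$, denoted by the same letter, and similarly for $\kappa'$ and $C$. Any finite set of polynomial identities, such as those given by the Nullstellensatz, holds with moderate coefficients. In particular Newton's method applies in $C$ and in $B$: at a smooth point, a moderate approximate solution with small error $\eta$ is within $\eta e^{o(1)}$ of an exact one.

\subsection{The estimate}
Let $Z'$ be a normal irreducible variety over $\kappa'$ with a finite surjection $x\colon Z'\to\mathbb A^{d'}$, where $d'\ge2$. A \emph{jet} is a pair $(w,\tx)\in Z'(C)\times B^{d'}$ with $\theta\tx=x(w)$. Its \emph{$\tau$-ball} consists of the jets within distance $\tau$, for a fixed affine embedding of $Z'$.

We consider polynomials $S$ in $q$-th roots of the digits $a_{j,i}$ of $\tx$, with coefficients in $\cO(Z'_C)$. The degree of $S$ is its total order of growth at infinity. The value of $S$ at a jet depends on the expansion. A bound for $S$ on a ball is required to hold for all expansions.

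\begin{proposition}\label{zeroest}
Let $\tau\in(0,1)$ and $c>0$ be constants. There exist $k_0$ and a dense open subset $\mathcal V\subseteq Z'^{\,k_0}$ with the following property. Let $S$ have degree at most $m$, where $m$ and $q$ may depend on $\nu$. Suppose that $|S|\le e^{-cm}$ on the $\tau$-balls of $k_0$ moderate jets, whose points $(w_1,\dots,w_{k_0})$ have shadow in $\mathcal V$. Then $|S|^{1/m}$ is small at every expansion of every moderate jet.
\end{proposition}

\begin{proof}
Suppose that $|S|^{1/m}\ge e^{-o(1)}$ at some moderate jet. Choose $R=e^{o(1)}\ge1$ bounding the digits of all the jets in question. Let $|\cdot|_R$ be the supremum norm on the domain where all digits are bounded by $R$. After taking a power, rescaling and halving $c$, we may assume that $m\to\infty$ and
\begin{equation}\label{hyp}
\deg S\le m,\qquad|S|_R=1,\qquad|S|\le e^{-cm}\ \text{on the balls}.
\end{equation}

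(A) We remove the digits $a_{j,i}$ with $i\ge1$ one at a time, keeping \eqref{hyp}. The new constant $c$ will depend only on the old one, on $\tau$ and on $Z'$. Let $y=a_{j,i}$ be the last remaining digit of $\tx_j$, which is now considered modulo $\xi^{i+1}$. Put $a=a_{j,i-1}$.

Changing the roots of $y$ does not change the jet. Replace $S$ by an elementary symmetric function of norm $1$ of its conjugates under $y^{1/q}\mapsto\zeta_qy^{1/q}$. We may thus assume that $S$ is a polynomial in $y$.

Let $\gamma\in(0,1)$ be a constant and put $Y=y/\pi$, where $|\pi|=e^\gamma$. Rescale $S$ to have norm $1$ on the larger domain where $|Y|\le1$. This can only improve the bound on the balls. Write $[\zeta]\equiv1+c_1\xi$ modulo $\xi^2$, so that $|c_1|=|p|^{1/(p-1)}$. For $\chi\in\mathbb Z_p$, the substitution
\[
(a,y)\longmapsto(\zeta^\chi a,\;y-\chi c_1a)
\]
does not change the jet. It turns $S$ into a polynomial $S_\chi$ satisfying the same bounds. Put
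\[
J=\Bigl\lceil\frac{cm}{2(1-\log\tau)}\Bigr\rceil,\qquad N=J+\lceil cm/\gamma\rceil,
\]
and consider the $N\times2N$ matrix of multiplication by $(S,S_\chi)$ modulo $Y^N$. Its maximal minors are polynomials of degree at most $Nm$ in the other variables. At a point with valuation ring $\cO$, they generate the Fitting ideal of $\cO[Y]/(Y^N,S,S_\chi)$.

Fix the other variables in one of the balls. Then $S$ and $S_\chi$ are bounded by $e^{-cm}$ on a disc $|Y-Y_0|\le\tau e^{-1}$ with $|Y_0|\le e^{-\gamma/2}$. So $S$, $S_\chi$ and $Y^N$ all lie in the ideal $((Y-Y_0)^J,\varpi)$, where $v(\varpi)=cm/2$. Every maximal minor therefore has valuation at least $Jcm/2$ on the balls.

Now choose a point $\omega$ in the space of the other variables, lying over the Gauss point of radius $R$, at which $S$ has Gauss norm $1$ in $Y$. Let $F_0$ be the Gauss field generated by $a$ and by the $q$-th roots of the remaining digits. The coordinates of $\omega$ in $Z'$ generate an extension $F/F_0$ of degree at most $\deg x$. The Fitting ideal of $\cO\langle Y\rangle/(S,S_\chi)$ at $\omega$ is generated by $\prod(\alpha'-\beta)$, where $\beta$ and $\alpha'$ run over the roots of $S$ and $S_\chi$ in the unit disc. For $g\in\Gal(\overline F/F)$, the roots of $S_{\chi(g)}$ are the $g\alpha+\chi(g)c_1a/\pi$, with $\alpha$ a root of $S$. Averaging over $g$ with Lemma~\ref{tate}, we find $\chi$ such that this product has valuation at most $(\gamma\deg x+o(1))m^2$. The same bound then holds for some maximal minor $S'$ at $\omega$.

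Choose $\gamma$ so small that $\gamma\deg x<c^2/(8(1-\log\tau))$. Since $Nm=O(m^2)$, a scalar multiple of $S'$ satisfies \eqref{hyp}.

(B) We are left with $S\in\cO(Z'_C)$ satisfying \eqref{hyp}. Let $\omega$ be a point over the Gauss point with $|S(\omega)|=1$, and let $l>-4c^{-1}\log\tau$ be an integer.

Pull back to $Z'$ a general complete intersection curve of multidegree $(e,\dots,e)$ in $\mathbb P^{d'}$. We get an irreducible curve of degree $e^{d'-1}\deg x$, which can be made to pass through about $e^{d'}/d'!$ general points. So for suitable $k_0$, general points $w_1,\dots,w_{k_0},w$ are smooth points of an irreducible curve of degree less than $k_0/l$. Let $H$ be the divisor at infinity on its smooth completion. By Riemann--Roch there are an integer $j$ and a rational function $\psi$ with
\[
\operatorname{div}\psi\ge jlH-j\textstyle\sum w_i,\qquad\psi(w)=1 .
\]
There is also a differential $\eta$ whose only poles are simple poles at $w$ and $w_1$, with residue $1$ at $w$. These data spread out over a finite cover of an open set $\{\Delta\ne0\}\subseteq Z'^{\,k_0+1}$, where $\Delta$ is a polynomial in the coordinates $x$. Let $\mathcal V$ be the locus where $\Delta(w_1,\dots,w_{k_0},\cdot)$ is not identically zero.

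For our points and $w=\omega$ we have $|\Delta|=e^{o(1)}$, so all the data are moderate. The residue theorem gives
\[
S(\omega)=-\sum_i\operatorname{Res}_{w_i}\bigl(S\,\psi^{\lceil m/jl\rceil}\eta\bigr).
\]
Each residue is a linear combination, with coefficients at most $e^{o(m)}$, of Taylor coefficients of $S$ at $w_i$ of order at most $m/l+j$. By Cauchy's estimate these are at most $e^{-cm/2}$. This contradicts $|S(\omega)|=1$.
\end{proof}

\section{Auxiliary sections}\label{aux}

Let $\tV$ be a smooth projective variety of general type over $\kappa$, of pure dimension $d\ge1$. Suppose that it is embedded in a product $P$ of three projective spaces, with canonical bundle $\cO(0,-1,1)$. Let $Z\subset\mathbb A^r$ be the corresponding $\mathbb G_m^3$-torsor, of dimension $d'=d+3$. The coordinates $x_j$ fall into three blocks and have multidegrees $e_j$. Choose multihomogeneous generators $g_\alpha$ of the ideal, of multidegrees $e_\alpha$, and generators of their syzygies. We scale them all to have coefficients in $W$.

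A vector $\tx\in B^r$ is \emph{normalized} if each block of $\theta\tx$ has norm $1$. We normalize by multiplying each block by a Teichm\"uller element. For a multihomogeneous function $s$ of the digits, $\|s\|$ denotes $|s|$ after normalization.

\subsection{Main statement}
Given $n$, let $\Lambda>0$ and $\tau\le e^{-(2n+2)\Lambda}$ be positive constants, and let $R=e^{o(1)}>1$. For $1\le\rho\le e^\Lambda$ put
\[
r_i=R^{i^2}\rho^i,\qquad r'_i=\tau r_{n+1+i}.
\]
Apply Lemma~\ref{approx} to $g_\alpha(\sum_iT_i\xi^i)$, with $\eta=\tau$ and $M$ a large constant. We obtain multihomogeneous polynomials $G_{\alpha,i}$ in the $a_{j,i}^{1/q}$. By density we may take their coefficients in a finite extension $L'$ of $L$. Let $\cD(\rho)$ be the set of points $(a_{j,i}^{1/q})$ which satisfy, after normalization,
\[
|a_{j,i}|\le r_i,\qquad|G_{\alpha,i}|\le r'_i .
\]
This means that $\tx\in B(r_0,\dots,r_n)^r$ and $g_\alpha(\tx)\in B(r'_0,\dots,r'_n)$.

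\begin{proposition}\label{siegel}
There exist $n$, a constant $\sigma>0$ and a multidegree $M\in\mathbb Q^3$, with $\cO(-M)$ big on $\tV$, such that the following holds for all $\Lambda,\tau$ as above and all sufficiently large $R=e^{o(1)}$. There is a finite cover of $\cD(e^\Lambda)$ by closed analytic domains $U_\mu$. For every $m$ sufficiently large and divisible (depending on $\nu$) there are rational functions $s_\mu$ of the $a_{j,i}^{1/q}$, of multidegree $mM$ and regular on $U_\mu$, such that
\begin{enumerate}[{\rm(1)}]
\item $\|s_\mu\|^{1/m}\le\rho e^{o(1)}$ on $U_\mu\cap\cD(\rho)$;
\item $\|s_\mu-s_{\mu'}\|^{1/m}\le\rho e^{-\sigma\Lambda+o(1)}$ on $U_\mu\cap U_{\mu'}\cap\cD(\rho)$;
\item $\|s_\mu\|^{1/m}\ge e^{-o(1)}$ at some $C$-point of some $U_\mu\cap\cD(1)$.
\end{enumerate}
\end{proposition}

\subsection{A dimension count}
On $\tV$, the Jacobian matrix $\bigoplus\cO(e_j)\to\bigoplus\cO(e_\alpha)$ has constant rank. Its kernel $\cT$ is an extension of the tangent bundle by $\cO^3$. Its image is the normal bundle $\cN$, which is also the kernel of the matrix of syzygies. Let $\mathbb G$ be the product over $P_{\mathbb Z}$ of the two Grassmann bundles parametrizing such subbundles. We keep the names $\cT,\cN$ for the tautological bundles. Put $\cK=\det\cT^\vee$, and let $\cA$ be an ample line bundle on $\mathbb G$.

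Writing $[i]$ for a summand of weight $i$, consider the graded algebra
\[
\cS=\Sym\Bigl(\cO[1]\oplus\bigoplus_{i=1}^n\cT^\vee[i]\oplus\bigoplus_{i=0}^n\cN^\vee[n+1+i]\Bigr).
\]
Locally it has $N=1+nd'+(n+1)(r-d')$ variables. For a rational $\varepsilon\in(0,1)$ put
\[
h=\frac1{N+1}\sum_{i=1}^n\frac1i,\qquad\cM=h(\varepsilon\cA-\cK).
\]
The following is Demailly's estimate, in a form which does not depend on the subvariety.

\begin{lemma}\label{count}
Given $\varepsilon$, there exist $n$ and $\sigma>0$ with the following property. Let $X_0\subseteq\mathbb G_k$ be an integral closed subscheme of dimension $d$, over any algebraically closed field $k$. Let $\mathcal G$ be a finitely generated graded $\cS|_{X_0}$-module of generic rank $\varrho$, and put $h^i_j=h^i(X_0,\mathcal G_j\otimes\cM^m)$. Then, as $m\to\infty$,
\[
\sum_{j<m}(h^0_j-h^1_j)-\sum_{(1-\sigma)m\le j<m}h^0_j\ \ge\ \varrho\,c(X_0)\,m^{N+d}-o(m^{N+d})
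\]
with $c(X_0)>0$.
\end{lemma}

\begin{proof}
For a torsion module, each sum $\sum_{j<m}h^i_j$ is $O(m^{N+d-1})$. So the leading terms depend only on the generic rank and are proportional to it. We may thus take $\mathcal G=\cS$ and replace $X_0$ by a generically finite cover $X_1$.

On the bundle of full flags of $\cT^\vee$ and $\cN^\vee$, let $L_1,\dots,L_{d'}$ and $L_{d'+1},\dots,L_r$ be the graded pieces. Choose a very ample $\cA'$ such that $\cA'-\cA$ and all $\cA'\pm L_l$ are nef. Cut the inverse image of $X_0$ by general members of $|\cA'|$ to get $X_1$. By B\'ezout's theorem, $\cA'^d\cdot X_1\le C_0\,\cA^d\cdot X_1$, where $C_0$ is independent of $X_0$, $k$ and $n$.

On $X_1$, the bundles $\cS_j\otimes\cM^m$ with $j<m$ are filtered by line bundles indexed by monomials. Multiply each exponent by its weight and divide by $m$. The resulting points $t$ become equidistributed in the simplex $\{t\ge0,\ \sum t\le1\}\subset\mathbb R^N$. The line bundle attached to $t$ has class $mh(\varepsilon\cA+\sum\eta_lL_l)$, where
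\[
\eta_l=\frac1h\sum_i\frac{t_{l,i}}i-1\quad(l\le d'),\qquad\eta_l=\frac1h\sum_i\frac{t_{l,i}}{n+1+i}\quad(l>d').
\]
The coordinates of $t$ have mean $1/(N+1)$, negative covariances, and $j$-th moments at most $j!/(N+1)^j$. As $\sum1/i$ diverges and $\sum1/i^2$ converges, $\eta=\sum|\eta_l|$ tends to $0$ in $L^2$ when $n\to\infty$. It is also bounded in every $L^j$. Hence the mean of $\eta+\eta^d$ tends to $0$.

The class $\varepsilon\cA+\sum\eta_lL_l$ becomes nef after adding $\eta\cA'$. For nef classes $A_1,A_2$, the algebraic Morse inequalities read $\widehat h^i(A_1-A_2)\le\binom di A_1^{d-i}A_2^i$. They hold in every characteristic, with an error term which is uniform on a finitely generated group of divisors (\cite{BGJKM}, \S3 and Appendix A). Together with Riemann--Roch, they give for our line bundle
\[
h^0-h^1\ge\frac{(mh)^d}{d!}\bigl(\varepsilon^d-C'_0(\eta+\eta^d)\bigr)\,\cA^d\cdot X_1-o(m^d),
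\]
and the same expression with the signs changed to $+$ bounds $h^0$ from above. Here $C_0'$ is independent of $X_0$, $k$ and $n$.

In exact sequences, $h^0-h^1$ is superadditive and $h^0$ is subadditive. Choose $n$ so that the mean of $C_0'(\eta+\eta^d)$ is less than $\varepsilon^d/2$. Then choose $\sigma$ so that the layer $\sum t\ge1-\sigma$ contributes less than $\varepsilon^d/4$ to the mean of $\varepsilon^d+C_0'(\eta+\eta^d)$.
\end{proof}

\subsection{Proof of Proposition~\ref{siegel}}
(A) \emph{A model.} Embed the two Grassmann bundles in projective spaces $P'$ and $P''$, by their Pl\"ucker bundles twisted by a large multidegree. On $\tV$ both $\det\cT$ and $\det\cN$ come from $P$. So the maps from $\tV$ to $P'$ and $P''$ are given by forms without common zero on $\tV$. Let $\cP\subset(P\times P'\times P'')_W$ be the closure of the graph of the rational map defined by these forms.

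The closure $\mathcal X$ of $\tV$ in $\cP$ lies in $\mathbb G_W$. The line bundles $\cK$ and $\cA=\cO(1,\dots,1)$ extend to $\cP$. At points within small distance of $\tV$, they are identified with line bundles on $P$, and the norms agree up to $e^{o(1)}$. Choose $\varepsilon$ with $\cK-\varepsilon\cA$ big on $\tV$. Take $n$ and $\sigma$ from Lemma~\ref{count}, and let $M$ be the multidegree of $\cM$.

(B) \emph{A filtration.} Enlarge $L'$ so that it contains elements of absolute values $R$ and $\tau$, denoted by the same letters, and an element $\varpi$ with $v(\varpi)=\Lambda$. Let $\mathcal L$ be the field of rational functions of multidegree $0$ in the $a_{j,i}^{1/q}$, over $L'$. We work locally on $\cP$ and dehomogenize. Let $\cR$ be the integral closure in $\mathcal L(T)$ of the $\cO_\cP$-algebra generated by $T$ and by
\begin{equation}\label{gens}
\frac\varpi T,\qquad\frac{a_{j,i}}{R^{i^2}}\Bigl(\frac\varpi T\Bigr)^i\quad(i\ge1),\qquad\frac{G_{\alpha,i}}{\tau R^{(n+1+i)^2}}\Bigl(\frac\varpi T\Bigr)^{n+1+i}.
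\end{equation}
It is finite over that algebra. It has the form $\bigoplus_j\cF^jT^{-j}$ for a decreasing filtration $\cF$, and $\operatorname{gr}=\cR/T\cR=\bigoplus_{j\ge0}\cF^j/\cF^{j+1}$.

The $\cO_C$-points of $\Spec\cR$ with $|T|=\rho|\varpi|$ correspond to the points of $\cD(\rho)$ up to scaling. Sections of $\cF^j$ are bounded there by $|T|^j$. Newton's method provides moderate points of $Z(B)$, so $\cD(1)$ is nonempty for $R$ large. Hence $\operatorname{gr}\ne0$. By Krull's theorem, $\Spec\operatorname{gr}$ has pure dimension
\[
1+\operatorname{trdeg}\mathcal L=1+(r-3)+nr=N+d.
\]

(C) \emph{The support.} The generators \eqref{gens} define a finite morphism from $\Spec\operatorname{gr}$ to a vector bundle over $\cP_k$. We claim that its image lies in $\Spec\cS|_{\mathcal X_k}$.

A closed point lifts to a point of some $\cD(\rho)$. Let $\tx$ be a corresponding normalized vector and $x=\theta\tx$. The $r'_i$ are small, so $x$ is within small distance of $Z$ and specializes to $\mathcal X_k$. Let $i\ge1$ and work modulo $\xi^{i+1}$. We have
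\[
g(\tx)=g\Bigl(\sum_{j<i}[a_j]\xi^j\Bigr)+\xi^i\,dg(x)\,a_i .
\]
The module $B(r_0,\dots,r_{i-1},r_i/R)$ is a ring, and it contains the first two terms. Thus $\|dg(x)a_i\|\le r_i/R$. Similarly, write $g(\tx)=\sum y_i\xi^i$ as in Lemma~\ref{approx}, and let $\Sigma$ be the matrix of syzygies. From $\Sigma(\tx)g(\tx)=0$ and $r_lr'_j\le r'_{l+j}/R$ for $l\ge1$, we get $\|\Sigma(x)\theta y_i\|\le r'_i/R$.

The matrices $dg$ and $\Sigma$ have constant rank on $\tV$, and their largest nonzero minors have norm $e^{o(1)}$. So for $R$ large, the reductions of $a_i/r_i$ and $\theta y_i/r'_i$ lie in $\cT$ and $\cN$. The latter reduction equals that of $G_i/r_i'$. This proves the claim.

The scheme $\Spec\cS|_{\mathcal X_k}$ also has pure dimension $N+d$. So every component of $\Spec\operatorname{gr}$ dominates one of its components. In particular $\varpi/T$ vanishes identically on none of them.

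(D) \emph{The section.} Filter $\operatorname{gr}$ by finitely many graded submodules, whose quotients are $\cS$-modules on reduced components of $\mathcal X_k$. At least one quotient has positive generic rank. By Lemma~\ref{count}, for $m$ large and divisible,
\[
\operatorname{length}H^0(\cF^0/\cF^m\otimes\cM^m)>\operatorname{length}H^0(\cF^{(1-\sigma)m}/\cF^m\otimes\cM^m).
\]
So there is a section lying in $\cF^{m_0}$ but not in $\cF^{m_0+1}$, with $m_0<(1-\sigma)m$. Lift it on a fixed finite affine cover of $\cP$, and divide the lifts by $\varpi^{m_0}$. This gives the $s_\mu$, and (1) and (2) hold.

As $\cR$ is normal, one of the lifts, divided by $T^{m_0+1}$, has a pole along a component of $T=0$. Take an $\cO_C$-point specializing to a general point of that component. Then $|T|=|\varpi|$ by (C), and $s_\mu$ has model norm greater than $|\varpi|$ there. This gives (3) for $m$ large.\qed

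\section{Jets of a disc}\label{disc}

Suppose that Theorem~\ref{discs} is false. For each $\nu$, choose $W$ and $f$ as in its statement, such that the special fiber contains no rational curve of degree at most $\nu$. Let $\mathfrak a$ be the ideal generated by $f$, and put $u=-\log\|f\|$ on the open unit disc over $L$. We normalize $v$ by $\max u=1$.

\subsection{Infinitely near points}
Let $Q$ be a closed point of a surface obtained from $\Spec W[[z]]$ by blowing up closed points. A point of the disc \emph{passes through} $Q$ if it specializes to $Q$. We put $v_Q=v(\m_Q)$ at such points and $v_Q=0$ elsewhere. This is a continuous function.

We call $Q$ \emph{free} if it lies on one component of the special fiber, and a \emph{node} if it lies on two. On the connected open set of points passing through a free $Q$, every vertical divisor has constant valuation. The frontier of this set is the divisorial point of the component through $Q$. If $Q_1,Q_2,\dots$ are consecutive nodes, then
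\begin{equation}\label{nodes}
\textstyle\sum v_{Q_i}\le v(p).
\end{equation}
Indeed, the sum of the valuations of the two components drops by $v_{Q_i}$ at each step.

An ideal of finite colength has finitely many base points $Q$, with multiplicities $\mu_Q$, and its valuation is $\sum\mu_Qv_Q$. By the proximity inequality \cite{Lip}, $\mu_Q$ is at least the sum of the multiplicities at the points lying on the exceptional curve of $Q$ or on its strict transforms.

Let $Y_1$ be obtained by blowing up the base points of $\mathfrak a$. The exceptional curve of a last base point $Q$ maps to the special fiber with degree $\mu_Q$. So all multiplicities of $\mathfrak a$ exceed $\nu$. Evaluating $u$ at $z=0$ gives $v(p)\le1/\nu$, and therefore
\[
\delta_0:=v(p)+\sum_{Q\text{ base point of }\mathfrak a}v_Q\ \le\ 2/\nu .
\]
In particular \S\ref{sequences} applies.

At a point $z$ of the disc with chosen roots, let $\iota$ be the $W$-homomorphism to $B$ given by $z\mapsto[z]$. It is defined on all fractions regular at $z$. Let $\tx$ be a vector over $B$ with $\theta\tx\ne0$. Its \emph{defect} $\df\tx$ is the least $\log D\ge0$ such that its normalization has entries in $A_D$. For several blocks we take the maximum.

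\begin{lemma}\label{lift}
Blow up a finite set of infinitely near points $Q$. Let $\cO$ be the local ring at the specialization of $z$, and put $\delta=v(p)+\sum v_Q(z)$. Then $\iota(\cO)\subseteq A_{e^\delta}$. Moreover $\df\iota(h)\le\delta$ for every rational function $h$ whose divisor on $\Spec\cO$ is vertical.
\end{lemma}

\begin{proof}
We have $\iota(W[[z]])\subseteq A$. Each blow-up divides by an element of valuation $v_Q(z)$ and localizes, so the first assertion follows from \eqref{unit} by induction. The function $h$ is a unit times a monomial in $p$ and these elements. So \eqref{unit} also gives the second assertion.
\end{proof}

\subsection{The limit variety}
Fix a point where $u=1$. For $0\le t<1$, let $D_t$ be its connected component in $\{u\ge1-t\}$. Over $C$ this is a single Galois orbit of closed discs. For a constant $t>0$, let $V_t\subseteq X_{\kappa'}$ be the Zariski closure of the shadows of the points $f(z)$, $z\in D_t(C)$. It is Galois invariant, hence defined over $\kappa$. There is a constant $t_1>0$ such that $V=V_t$ is independent of $t\le t_1$.

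For each form $g$ in the ideal of $V$, there is a constant $c_0>0$ such that
\begin{equation}\label{close}
|g(f)|\le e^{-2c_0}\|f\|^{\deg g}\quad\text{on }D_{t_1}.
\end{equation}
Otherwise, points where the ratio is nearly maximal would have their shadow outside $V$.

\begin{lemma}\label{limit}
The variety $V$ is irreducible over $\kappa$, of dimension at least $2$, and its geometric components are of general type.
\end{lemma}

\begin{proof}
For a form $g$ over $\kappa$, put $\lambda_t(g)=\lim_\nu\inf_{D_t}v(g(f))-\deg g$. This is additive in $g$, because the supremum norm on $D_t$ is multiplicative over $L$. It differs by at most $t\deg g$ from $\lim_\nu\inf_{D_t}(v(g(f))-u\deg g)$. So its limit as $t\to0$ is positive if $g$ vanishes on $V$, and zero otherwise. Hence the ideal of $V$ is prime.

On a disc of $D_0$, the norm $\|f\|$ is constant, and it increases outside. The reduction of $f$ on this disc is thus a nonconstant polynomial vector without zeros. It parametrizes a rational curve $\Gamma$ of degree greater than $\nu$. Fix $e$. The integral forms of degree $e$ in the ideal of $V$ over $L$ are moderate combinations of a fixed basis, so they vanish on $\Gamma$ by \eqref{close}. The Hilbert function of $V$ at $e$ is therefore at least that of $\Gamma$. For $\nu>e$, the latter is at least $\binom{e+2}2$, by projection to a plane. So $\dim V\ge2$.

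Finally, spread out a resolution of a geometric component over a variety over $\overline K$. General closed fibers are of general type by hypothesis. So is the generic fiber, by the invariance of plurigenera \cite{Siu}.
\end{proof}

\begin{lemma}\label{equations}
Let $g$ and $c_0$ be as in \eqref{close}, and let $t<t_1$. Then $\|\iota(g(f))\|\le e^{-c_0}\|f\|^{\deg g}$ on $D_t$.
\end{lemma}

\begin{proof}
Let $z\in D_t$. Starting from $Y_1$, blow up the specialization of $z$ as long as it is a node. After finitely many steps, the divisorial points of the components through it lie in $D_{t_1}$. Let $f_j$ generate $\mathfrak a$ in the local ring $\cO$ at that stage. By \eqref{close} and normality, $g(f)/f_j^{\deg g}\in p^l\cO$ with $lv(p)\ge2c_0-o(1)$. Now apply Lemma~\ref{lift}, in which $\delta=o(1)$ by \eqref{nodes}.
\end{proof}

\subsection{Passing to a resolution}
Let $\tV\to V$ be a projective resolution. Embed $\tV$ as in \S\ref{aux}, taking $\tV\to\mathbb P^{r_0}$ as the first factor. The other two factors are given on $V$ by vectors of forms $\varphi_1,\varphi_2$ of degrees $d_1,d_2$, which we scale to have coefficients in $W$. The function
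\[
\beta=-\log\|\varphi_1(f)\|-\log\|\varphi_2(f)\|-(d_1+d_2)u\ \ge0
\]
measures the proximity of $f$ to their base loci. As $f$ lies only approximately on $V$, it need not lift to $\tV$ where $\beta$ is large. We cut this part of the disc away.

\begin{proposition}\label{cut}
Given $n$ and a constant $c\in(0,1)$, there is a constant $C_1\ge1$ with the following property. For every constant $t\in(0,t_1)$, there are an affinoid $\Omega\subseteq D_t$ and $h_1,h_2\in W[[z]]$ without zeros on $\Omega$, such that
\[
\tx=\iota\bigl(f,\ \varphi_1(f)/h_1,\ \varphi_2(f)/h_2\bigr)
\]
satisfies:
\begin{enumerate}[{\rm(1)}]
\item points of $D_t$ with $\beta=o(1)$ lie in $\Omega$, and $\df\tx=o(1)$ there;
\item $\beta\le C_1t$ and $\df\tx\le C_1t$ on $\Omega$;
\item $\df\tx-c\beta+cu\le c(1-t)+o(1)$ on the frontier of $\Omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
On $Y_1$, the ideal $(\varphi_\ell(f))\mathfrak a^{-d_\ell}$ is the product of an invertible ideal and an ideal $\mathfrak c_\ell$ of finite colength. From now on, base points and multiplicities are those of $\mathfrak c_1\mathfrak c_2$. Thus $\beta\ge\sum\mu_Qv_Q$. Put $\delta=\delta_0+\sum v_Q$. Fix an integer $\mu_0\ge1+1/c$. Call $Q$ \emph{high} if $\mu_Q\ge\mu_0$ and \emph{low} otherwise. Let $\delta_{\rm high}$ be the sum of the $v_Q$ over the high points.

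(A) \emph{Construction.} A \emph{chain} is a sequence $Q_1,\dots,Q_l$ of consecutive free low points of equal multiplicity. Each $\mathfrak c_\ell$ then has a constant multiplicity $\mu_\ell$ along it. Choose parameters $w,y$ at $Q_1$, with $w=0$ vertical and $y=0$ passing through all the $Q_i$. At points passing through $Q_1$, both $v(w)$ and the part $\delta(Q_1)$ of $\delta$ which precedes $Q_1$ are constant. Put $j=\lfloor l/(\mu_0+n)\rfloor$. Call the chain \emph{long} if
\[
c\,j\,v(w)\ge\delta(Q_1)+ct .
\]
Its \emph{hole} is then the set of points passing through $Q_{j+1}$. We have $\beta\ge jv(w)\ge t$ on the closure of the hole.

Two holes are nested or disjoint. For each maximal hole choose one long chain defining it, and let $F\in W[[z]]$ define the image of its curve $y=0$. Let $h_\ell$ be the product of all the $F^{\mu_\ell}$ and of the greatest common divisor of the entries of $\varphi_\ell(f)$. Let $\Omega$ be the subset of $D_t$ outside the holes where $\delta_{\rm high}\le t$ and $\beta\le C_1t$.

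Blow up all base points. Outside the holes, each $\varphi_\ell(f)/h_\ell$ is then locally a function with vertical divisor times a unimodular vector, and so is $f$. Lemma~\ref{lift} gives $\df\tx\le\delta$ there. As $\delta\le\delta_0+\beta$, this proves (1).

(B) \emph{The bound on $\Omega$.} The low points through which $z\in\Omega$ passes form fewer than $\mu_0$ strings of constant multiplicity. By the proximity inequality, such a string consists of a first point, then some nodes lying on an older component, then a chain. The first point and the nodes contribute at most $2v(p)$ to $\delta$. The chain is not long, since $z$ is in no hole. So it contributes at most
\[
lv(w)\le(\mu_0+n)\bigl(\delta(Q_1)/c+t+v(p)\bigr).
\]
By induction on the strings, $\delta\le C't$ with $C'$ depending only on $n$ and $c$. Take $C_1=1+C'/c$. This proves (2).

(C) \emph{The frontier.} There are four cases. If $\beta=C_1t$, then (3) follows from (B).

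On the frontier of $D_t$, the function $u$ equals $1-t$ and is not locally constant. So the point passes through no free base point, and $\delta=o(1)$ by \eqref{nodes}.

Similarly, a point on the frontier of $\{\delta_{\rm high}\le t\}$ passes through no free low point. There $\delta=t+o(1)$ and $\beta\ge\mu_0t$, which gives (3).

Finally consider the frontier of a maximal hole, where $v(y)=jv(w)$. The other chosen curves $F$ do not pass through $Q_1$, since otherwise their holes would be comparable to this one. The weak transform of $\mathfrak c_\ell$ at $Q_1$ has order $\mu_\ell$ and lies in $(y,w^l)^{\mu_\ell}$. Hence, up to a function with vertical divisor,
\[
\varphi_\ell(f)/h_\ell=\psi_0+w^ly^{-\mu_\ell}\psi_1,
\]
where $\psi_0,\psi_1$ are regular at $Q_1$ and $\psi_0$ is unimodular. Put $D=e^{\delta(Q_1)}$. By Lemma~\ref{lift} and \eqref{unit},
\[
\iota(w^ly^{-\mu_\ell})\in[w]^l[y]^{-\mu_\ell-n}A_D .
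\]
As $l>(\mu_\ell+n)j$, we get $\df\tx\le\delta(Q_1)\le c\beta-ct$, which gives (3).
\end{proof}

\section{Proof of Theorem~\ref{discs}}\label{proof}

We keep the assumptions of \S\ref{disc} and derive a contradiction. By Lemma~\ref{limit}, Proposition~\ref{siegel} applies to $\tV$ and provides $n,\sigma,M$. As $\cO(-M)$ is big, there are a rational $c\in(0,1)$, an integer $N\ge1$ and a nonzero section $b$ on $\tV$ of multidegree
\begin{equation}\label{degree}
N\bigl(-M-c\,(1+d_1+d_2,-1,-1)\bigr).
\end{equation}
Take $C_1$ from Proposition~\ref{cut}. For a constant $t\in(0,t_1)$, put
\[
\Lambda=(C_1+2)t/\sigma,\qquad-\log\tau=(2n+2)\Lambda+N(C_1+2)t .
\]
Let $\Omega$ and $\tx$ be given by Proposition~\ref{cut}. On $\Omega$, the vectors $\iota(\varphi_\ell(f))$ have defect at most $\beta+o(1)$, so the $\iota(h_\ell)$ have defect $O(t)$. The forms $g_\alpha(x,\varphi_1(x),\varphi_2(x))$ vanish on $V$. By Lemma~\ref{equations}, the normalization of $\tx$ satisfies $\|g_\alpha(\tx)\|\le e^{-c_0+O(t)}$, with $c_0$ independent of $t$. We fix $t$ so small that
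\begin{equation}\label{tube}
\|g_\alpha(\tx)\|\le\tau\quad\text{on }\Omega .
\end{equation}
Let $s_\mu$ be the functions of Proposition~\ref{siegel}.

\subsection{The maximum principle}
Consider the points $z_1\in D_{t/2}(C)$ such that $\varphi_1$, $\varphi_2$ and $b$ do not vanish at the shadow of $f(z_1)$. Normalize $\tx(z_1)$ and multiply its blocks by arbitrary Teichm\"uller elements of absolute value $e^{o(1)}$. We call the resulting vectors \emph{test vectors}. They are moderate by Proposition~\ref{cut}(1). Since $V_{t/2}=V$, the shadows of their images under $\theta$ are Zariski dense in $Z_{\kappa'}$.

\begin{lemma}\label{max}
Let $\tx_1$ be a test vector and suppose $\|\tx'-\tx_1\|\le\tau e^{o(1)}$. Then $\|s_\mu\|^{1/m}\le e^{-ct/2+o(1)}$ at every expansion of $\tx'$ lying in $U_\mu$.
\end{lemma}

\begin{proof}
Each block of $\tx_1$ has an entry with moderate inverse. So $\tx'=(1+E)\tx_1$ for a block diagonal matrix $E$ over $B$ with $\|E\|\le\tau e^{o(1)}$. Apply Lemma~\ref{cover} to $(1+E)\tx$ on $\Omega_C$, truncating the power series and taking $\eta$ very small. Restrict to a suitable point of $\mathbb D$ and normalize. We get a smooth affinoid curve $\Omega'$, finite over $\Omega_C$, with a point above $z_1$ which carries the given expansion up to scaling. By \eqref{tube}, every point of $\Omega'$ maps to $\cD(\rho)$ with $\log\rho=\df\tx+o(1)$.

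Represent $b$ on the standard charts by rational functions $b_j$ of the digits of level $0$. On $\Omega'$ they have norm at most $e^{o(1)}$, and they agree on overlaps up to $\tau e^{o(1)}$. Put
\[
\Psi=\frac1m\log\|s_\mu\|+\frac1N\log\|b_j\|-c\beta+cu,
\]
taking the maximum over the charts which contain the point. By \eqref{degree}, this expression equals
\[
\frac1m\log|s_\mu|+\frac1N\log|b_j|+c\log|h_1h_2|,
\]
which is subharmonic for fixed $\mu$ and $j$.

The first term of $\Psi$ is at most $C_1t+o(1)$ and the second is at most $o(1)$. Where $\Psi\ge c(1-t)$, they are therefore at least $-t$ and $-(C_1+1)t$ respectively. By the choice of $\Lambda$ and $\tau$, the functions $s_\mu$ and $b_j$ are then larger than the errors on the overlaps. So near such a point $\Psi$ does not depend on the charts, and is subharmonic.

On the boundary of $\Omega'$ we have $\Psi\le c(1-t)+o(1)$, by Propositions~\ref{siegel}(1) and \ref{cut}(3). By the maximum principle (\cite{Thu}, \S3.1) this bound holds on all of $\Omega'$. Above $z_1$ we have $u\ge1-t/2$, while $\beta$ and $\log\|b_j\|$ are $o(1)$. The lemma follows.
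\end{proof}

\subsection{Conclusion}
It remains to turn the $s_\mu$ into a polynomial to which Proposition~\ref{zeroest} applies.

(A) \emph{Gluing.} Cover $Z$ by finitely many affine open sets $Z^\circ=\{\Delta\ne0\}$, where $\Delta$ is divisible by a coordinate of each block. We require that on $Z^\circ$ some $r-d'$ of the $g_\alpha$ have invertible Jacobian with respect to $r-d'$ of the coordinates. The other $d'$ coordinates are called free. For a sufficiently small constant $\lambda>0$, the affinoid
\[
\mathfrak D=\bigl\{|a_{j,i}|\le e^\lambda,\ \ |\Delta(a_0)|\ge e^{-\lambda},\ \ |G_{\alpha,i}|\le\tau e^\lambda\bigr\}
\]
lies in $\cD(e^{O(\lambda)})$, and $|s_\mu-s_{\mu'}|\le e^{-2tm}$ on it. This affinoid and its cover do not depend on $m$. By Tate's acyclicity theorem and the open mapping theorem, for $m$ large there is $s\in\cO(\mathfrak D)$ with $|s-s_\mu|\le e^{-tm}$. Fix an $m$ which works for all the $Z^\circ$.

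Let $\tx^*$ be a normalized vector with an expansion as in Proposition~\ref{siegel}(3). Choose $Z^\circ$ containing the shadow of $\theta\tx^*$. By Newton's method, $\tx^*$ is the sum of a point of $Z^\circ(B)$ and a vector $e^*$ whose free coordinates vanish, with $\|e^*\|\le\tau e^{o(1)}$.

(B) \emph{Passing to the free coordinates.} Let $w\in Z^\circ(C)$, and choose digits $a_{j,i}$ lifting its free coordinates to $B$. As $Z^\circ$ is \'etale over $\mathbb A^{d'}$, they determine a point of $Z^\circ(B)$. Let $\Phi$ be the sum of this point and $e^*$. Since $\xi$ is nilpotent, finitely many Newton steps express $\Phi$ as a rational function of $[w]$ and the $[a_{j,i}]$.

Let $U$ be the affinoid where $w$, $1/\Delta(w)$ and the free digits are bounded by $e^{\lambda'}$. For a small constant $\lambda'>0$ and $\eta\le\tau$, the space $U'$ of Lemma~\ref{cover} maps to $\mathfrak D$. Let $U_q$ be the smooth affinoid obtained from $U$ by adjoining $q$-th roots of the free digits. Then $U'$ is finite and flat over $U_q\times\mathbb D$. Take a suitable coefficient of the characteristic polynomial of $s$, say the $l$-th, and restrict it to the point of $\mathbb D$ given by $\tx^*$. With $m_1=lm$, we obtain $S_1\in\cO(U_q)$ such that:
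\begin{itemize}
\item $|S_1|\le e^{O(m_1)}$ everywhere;
\item $|S_1|^{1/m_1}\ge e^{-o(1)}$ at the point given by $\tx^*$;
\item $|S_1|\le e^{-ctm_1/3}$ on the $\tau$-ball of the jet given by any test vector $\tx_1$ with shadow in $Z^\circ$.
\end{itemize}
Here the jet given by $\tx_1$ consists of its free coordinates and the nearby point of $Z^\circ$. The last bound is Lemma~\ref{max}, since by \eqref{tube} the values of $\Phi$ on the ball are within $\tau e^{o(1)}$ of $\tx_1$.

(C) \emph{Truncation.} Replace $S_1$ by a large power, multiplying $m_1$ accordingly. It then lifts to a power series in $w$, $1/\Delta$ and the $a_{j,i}^{1/q}$, of norm $e^{O(m_1)}$ for the radius $e^{\lambda'}$. Truncating in degree $O(m_1)$ changes its values at moderate points by at most $e^{-tm_1}$.

Let $Z'$ be the normalization of $\mathbb A^{d'}$ in the component of $Z^\circ_{\kappa'}$ which contains the shadow of $\theta\tx^*$. This component is open in $Z'$. Choose a function on $Z'$ which vanishes on the complement but not at that shadow. Multiplying by a power of it, with exponent $O(m_1)$, we get a polynomial $S$ as in \S\ref{zero}, of degree $O(m_1)$. It is bounded by $e^{-ctm_1/4}$ on the balls above, and $|S|^{1/m_1}\ge e^{-o(1)}$ at a moderate jet.

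The shadows of the test vectors are Zariski dense. So we can choose $k_0$ of them with shadow in the open set $\mathcal V$ of Proposition~\ref{zeroest}. This contradicts that proposition, and Theorem~\ref{discs} is proved.\qed

\section{N\'eron models}\label{neron}

\begin{theorem}\label{main}
Let $X_K$ be a smooth projective variety over a number field $K$. Suppose that $X_{\overline K}$ contains no rational curve, and that its irreducible closed subvarieties of dimension at least $2$ are of general type. Let $X$ be the closure of $X_K$ in $\mathbb P^{r_0}_{\cO_K}$. Then $X_S$ is the N\'eron model of $X_K$ over some dense open subscheme $S\subseteq\Spec\cO_K$.
\end{theorem}

\begin{proof}
Let $d_0$ be given by Theorem~\ref{discs}. The scheme of nonconstant morphisms $\mathbb P^1\to X$ of degree at most $d_0$ is of finite type over $\cO_K$, and its generic fiber is empty. Choose $S$ over which it is empty, with $X_S$ smooth over $S$ and $S$ \'etale over $\mathbb Z$. By \cite{LT}, 2.4(1) and 2.5, it suffices to check the mapping property over the completed strict henselizations of $S$. These are rings $W=W(k)$.

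Let $Y$ be smooth over $W$, let $f_L\colon Y_L\to X_L$ be a morphism, and let $y\in Y(k)$. The ring $\cO_{Y,y}$ is factorial, so $f_L$ is given near $y$ by coprime functions $f_0,\dots,f_{r_0}$. The ideal they generate contains a power of $p$ and is not contained in $(p)$. Suppose that it is a proper ideal. Choose a smooth formal arc in $Y_k$ through $y$ on which some $f_j$ is not identically zero, and lift it to a surjection $\widehat\cO_{Y,y}\to W[[z]]$. The images of the $f_j$ generate a $(p,z)$-primary ideal. By Theorem~\ref{discs}, $X_k$ contains a rational curve of degree at most $d_0$, contrary to the choice of $S$.

So $f_L$ extends to a neighborhood of every $y$. The extensions are unique and glue, because $X$ is separated.
\end{proof}

\begin{theorem}\label{surfaces}
For a smooth projective surface $X_K$ over a number field $K$, the following are equivalent:
\begin{enumerate}[{\rm(1)}]
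\item $X_{\overline K}$ contains no rational curve;
\item for every finite extension $K'/K$, the surface $X_{K'}$ has a N\'eron model over a dense open subscheme of $\Spec\cO_{K'}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (1). The mapping property can be checked after a finite \'etale base change, so we may assume that $X_K$ is geometrically connected. If it is of general type, Theorem~\ref{main} applies.

Otherwise we use the classification of surfaces. The surface $X_{\overline K}$ is minimal and not ruled. It is neither a K3 nor an Enriques surface, since these contain rational curves \cite{MM}. So in Kodaira dimension $0$ it has a finite \'etale cover which is an abelian surface. In Kodaira dimension $1$, all fibers of its elliptic fibration are multiples of smooth curves. By the canonical bundle formula the orbifold base is hyperbolic. Hence a finite \'etale cover of $X_{\overline K}$ is a smooth genus one fibration over a curve of genus at least $2$. In both cases the description spreads out, and shows that almost all geometric fibers of a model contain no rational curve. We conclude by \cite{LT}, 4.13.

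Conversely, let $\phi\colon\mathbb P^1_{K'}\to X_{K'}$ be nonconstant. Suppose that $X_{K'}$ has a N\'eron model $X'$ over a discrete valuation ring $\cO$ with uniformizer $\pi$. Then $\phi$ extends to the two models $\mathbb P^1_\cO$ with coordinates $z$ and $z/\pi$. Neither extension contracts the special fiber, because the image is proper and flat over $\cO$. But the affine line with coordinate $z/\pi$ maps to the first model, and this map contracts its special fiber. This is a contradiction.
\end{proof}

\begin{remark}\label{flop}
Let $X$ be a smooth proper model over a discrete valuation ring, with connected fibers. If a N\'eron model $X'$ exists, the morphism $X\to X'$ is proper and birational and contracts no divisor. It is then an isomorphism, by purity of the exceptional locus. So a variety with two smooth proper models which differ by a flop has no N\'eron model at that prime. This cannot happen for curves.
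\end{remark}

\begin{remark}
The proof gives no explicit value for $d_0$, and hence no bound for the excluded primes. It also leaves open whether, in dimension at least $3$, the hypothesis on subvarieties in Theorem~\ref{main} can be dropped.
\end{remark}

\end{document}
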